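\documentclass[a4paper, oneside, 11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{parskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Qu}{\mathrm{Quot}}
\newcommand{\ab}{\mathrm{ab}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

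\begin{document}

\title{On the reduced Whitehead group of Iwasawa algebras\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $l$ be an odd prime, $G$ an extension of $\Z_l^d$ by a finite group and $\QQ G$ the total ring of fractions of its Iwasawa algebra. We determine $SK_1(\QQ G)$ for all $d$ and all pro-$l$ groups $G$ of this kind. Each Wedderburn component contributes a cyclic group of roots of unity times an explicit group of measures on the primitive vectors of $\Z_l^d$. The result is trivial for $d\leq 2$, but it can be uncountable for $d=3$. Nevertheless, for all $d$ and without the pro-$l$ assumption, an element of $K_1(\QQ G)$ is determined by its reduced norm together with its image in relative $K_0$.
\end{abstract}

\section{Introduction}

Throughout, $l$ is an odd prime and $\oo$ is the ring of integers of a finite unramified extension of $\Q_l$, with residue field $\F$ and Frobenius $\varphi$. Let $G$ be a profinite group with a finite normal subgroup $H$ such that $G/H\cong\Z_l^d$, $d\geq 1$. We write $\Lambda G=\oo[[G]]$ and $\QQ G=\Qu(\Lambda G)$. The algebra $\QQ G$ is semisimple and finite over its centre. It comes with the localization sequence
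$$K_1(\Lambda G)\rightarrow K_1(\QQ G)\stackrel{\partial}{\rightarrow}K_0T(\Lambda G)$$
and with the reduced norm
$$\nr: K_1(\QQ G)\rightarrow Z(\QQ G)^\times,$$
whose kernel is the reduced Whitehead group $SK_1(\QQ G)$.

For a totally real extension with such a Galois group and $d=1$, the main conjecture of Ritter and Weiss \cite{RW1} asks for a unique $\Theta\in K_1(\QQ G)$ whose reduced norm is the Iwasawa $L$-function and whose boundary is the class $\mho$ attached to the Iwasawa module. Under the hypothesis $\mu=0$, the existence of $\Theta$ was proved in \cite{RW2} and \cite{Ka}. The $L$-function alone determines $\Theta$ precisely if $SK_1(\QQ G)=1$. Groups with $d>1$ arise when the cyclotomic extension is replaced by a $\Z_l^d$-extension, as is natural over a CM field.

With a view to the uniqueness problem, Lau \cite{La1} described the skew fields in $\QQ G$ for pro-$l$ groups with $d=1$. She also showed that their centres have cohomological dimension $3$, so that a conjecture of Suslin predicts $SK_1(\QQ G)=1$. In \cite{La2} she reduced this prediction to pro-$l$ groups with unramified coefficients. Forr\'as studied the Wedderburn decomposition for arbitrary $H$ in \cite{Fo1}, and for semidirect products $H\rtimes\Z_l^d$ in \cite{Fo2}. Recently, Ritter and Weiss \cite{RW3} approached the case $d=1$ through the filtration of an order by the powers of a prime element; their paper leaves the vanishing open. For $d\geq 2$ the centres have cohomological dimension at least $4$, and Suslin's conjecture makes no prediction. Here we compute $SK_1(\QQ G)$ for all pro-$l$ groups $G$ as above, split or not, in every dimension.

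In Section 2, we show that each Wedderburn component is a matrix ring over a skew field $D(P)$, where $P$ is a subquotient of $G$ with cyclic torsion subgroup $C$. Let $n$ be the Schur index of $D(P)$ and let $S$ be the set of primitive vectors of $P/C\cong\Z_l^d$. Every $\gamma\in S$ determines a one-dimensional subgroup of $P$. The image of its centre in $P/Z(P)$ is a finite abelian group, and we denote by $\rho(\gamma)$ the order of this group divided by its exponent.

Section 3 reduces the computation to the units of an order. In Section 4, we prove our main result, Theorem \ref{main}:
$$SK_1(D(P))\ \cong\ \frac{\{\xi\in C:\xi^n=1\}}{[P,P]}\ \times\ \oo[[S]]/\rho\,\oo[[S]],$$
where $\oo[[S]]$ is the group of $\oo$-valued measures on $S$. The first factor resembles the formula for tame totally ramified division algebras over henselian fields (see \cite{HW}). The second factor is zero or uncountable. Both vanish for $d\leq 2$, and we give a group with $d=3$ for which neither does.

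In Section 5, we show that the pair $(\nr,\partial)$ is injective on $K_1(\QQ G)$ for all $d$ and all finite $H$. Thus an element with prescribed reduced norm and boundary is always unique. From dimension $3$ on, however, uncountably many classes in $K_0T(\Lambda G)$ can belong to one and the same reduced norm.

The main tool is the integral logarithm of Oliver and Taylor \cite{Ol}. Section 2 follows Roquette's method \cite{Ro}. Section 3 is Quillen's proof of Gersten's conjecture \cite{Qu}, carried out with the resolution that Schneider and Venjakob \cite{SV1} and Witte \cite{Wi} use for skew power series rings. For $d=1$, our order and the commutators with its prime element are those considered in \cite{RW3}. Lemma \ref{comm} is a relative of Coleman's description of logarithmic derivatives \cite{Co}.

\section{The skew fields in $\QQ G$}

The group $G$ is topologically finitely generated and has finite conjugacy classes. It therefore contains an open central subgroup $\Gamma_0\cong\Z_l^d$, and $\QQ G$ is a twisted group algebra of $G/\Gamma_0$ over the field $\QQ\Gamma_0$.

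\begin{definition}
A pro-$l$ group $P$ is called basic if it has a finite cyclic normal subgroup $C$ with $\Gamma:=P/C\cong\Z_l^d$.
\end{definition}

If $C=1$, we let $D(P)$ be the field $\QQ P$. Otherwise we use the following notation. The group $C=\langle h\rangle$ has order $l^m$, and $z=h^{l^{m-1}}$, which is central of order $l$. We put $C_k=\{\xi\in C:\xi^k=1\}$ and write $\bar g\in\Gamma$ for the image of $g\in P$. Moreover, $Z$ is the centre of $P$ and
$$c(g)=\mbox{order of } gZ \mbox{ in } P/Z,\qquad e=\mbox{exponent of } P/Z,\qquad l^s=c(h).$$

\begin{lemma}\label{group}
Let $g\in P$ and $\xi\in C$.
\begin{enumerate}
\item The conjugacy class of $g$ is $gC_{c(g)}$ and has $c(g)$ elements. In particular, $[P,P]=C_e$ has order $e$, the image of $P$ in $\mathrm{Aut}(C)$ has order $l^s$, and $s<m$.
\item The elements with the same $l$-th power as $g$ are the $gz^i$. The element $g^l\xi$ is an $l$-th power if and only if $\xi\in C^l$.
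\item For $k\geq m$, the element $g^{l^k}$ is central and depends only on $\bar g$.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
For $\alpha\equiv 1\bmod l$, set $[k]_\alpha=1+\alpha+\dots+\alpha^{k-1}$. As $l$ is odd, $[k]_\alpha$ and $k$ have the same $l$-adic valuation. Hence the $[k]_\alpha$ run through all residues modulo $l^m$. If $g^{-1}hg=h^\alpha$, then
\begin{equation}\label{power}
(g\xi)^k=g^k\xi^{[k]_\alpha}.
\end{equation}
Since $\Gamma$ is torsion-free, this gives (ii).

If $x^{-1}gx=g\xi$ and $x^{-1}hx=h^\beta$, then $x^{-k}gx^k=g\xi^{[k]_\beta}$. Thus the class of $g$ is $g\langle\xi\rangle$, where $x$ is chosen so that the order of $\xi$ is maximal. By (\ref{power}), $g^k$ is central if and only if $\xi^k=1$. This proves (i), and (iii) follows from (i) and (\ref{power}).\hfill$\Box$

Next, we define the function that appears in the main theorem. Put $S=\Gamma\setminus\Gamma^l$. For $\gamma\in S$, let $P_\gamma$ be the preimage of $\gamma^{\Z_l}$ in $P$, and let $b(\gamma)$ be the order of the automorphism of $C$ induced by $\gamma$. We set
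$$A_\gamma=Z(P_\gamma)Z/Z,\qquad \rho(\gamma)=|A_\gamma|/\exp(A_\gamma).$$
Thus $\rho(\gamma)=1$ if and only if $A_\gamma$ is cyclic.

\begin{lemma}\label{rho}
The functions $b$ and $\rho$ are locally constant on $S$, their product divides $l^s$, and
$$b(\gamma)\rho(\gamma)=\min\{c(g):\ g\in P \mbox{ is not an $l$-th power},\ \bar g=\gamma^{l^k}\mbox{ for some }k\geq 0\}.$$
\end{lemma}
\textbf{Proof:}
Let $g_1$ lift $\gamma$ and write $b=b(\gamma)$. Then $Z(P_\gamma)=g_1^{b\Z_l}\times C^b$, and $C^b\neq 1$. Hence $b$ and $A_\gamma$ depend only on $g_1Z$, which gives the first claim.

The abelian group $Z(P_\gamma)$ needs exactly two generators. Choose a surjection $\Z_l^2\to Z(P_\gamma)$. The primitive vectors are those that do not map to $l$-th powers. By the elementary divisor theorem for the kernel of $\Z_l^2\to A_\gamma$, the number $\rho(\gamma)$ is therefore the minimum of $c$ on $Z(P_\gamma)\setminus Z(P_\gamma)^l$.

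An element $g=g_1^j\xi$ of $P_\gamma$ fails to be an $l$-th power if and only if $l\nmid j$ or $\xi$ generates $C$. By (\ref{power}), the map $g\mapsto g^b$ sends these elements onto $Z(P_\gamma)\setminus Z(P_\gamma)^l$. For each of them, one of the commutators $[g,h]$ and $[g,g_1]$ has order $b$. Lemma \ref{group}(i) gives $b\mid c(g)$, so $c(g)=b\,c(g^b)$. Thus $b\rho(\gamma)$ is the minimum of $c$ on the elements of $P_\gamma$ that are not $l$-th powers. In particular, it divides $c(h)=l^s$.

Finally, raising $g$ to a power in $\Z_l^\times$ changes neither $c(g)$ nor the property of being an $l$-th power, and a generator $\xi$ of $C$ may be replaced by $g_1^{l^m}\xi$. The minimum is thus attained with $\bar g=\gamma^{l^k}$.\hfill$\Box$

We now put
$$\nu=1+z+\dots+z^{l-1},\qquad \OO=\Lambda P/\nu\Lambda P,\qquad R=\Lambda Z/\nu\Lambda Z,\qquad \pi=h-1.$$
In $\OO$, the element $h$ is a primitive $l^m$-th root of unity. Since $Z\cong(C\cap Z)\times\Z_l^d$, the ring $R$ is a power series ring in $d$ variables over $\oo[\zeta]$, where $\zeta$ generates $C\cap Z$. Any set of representatives of $P/Z$ is an $R$-basis of $\OO$. We define
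$$D(P)=\Qu(R)\otimes_R\OO.$$

\begin{lemma}\label{order}
\begin{enumerate}
\item We have $\pi\OO=\OO\pi$ and $\OO/\pi\OO=\F[[\Gamma]]$. The ring $\OO$ is a noetherian local domain of finite global dimension.
\item $D(P)$ is a skew field with centre $\Qu(R)$ and Schur index $n=[P:Z]^{1/2}$, and $\OO[1/l]$ is an Azumaya algebra over $R[1/l]$.
\item For $g\in P$ we have $\nr(g)=g^n$ and $c(g)\mid n$. The reduced trace $\tr(g)$ vanishes unless $g\in Z$.
\item For $u\in\OO$ we have $\nr(u)\equiv u^n\bmod\pi\OO$.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
If $g^{-1}hg=h^\alpha$, then
\begin{equation}\label{pi}
\pi g=g\,(1+h+\dots+h^{\alpha-1})\,\pi,
\end{equation}
and the middle factor is a unit congruent to $1$ modulo $\pi$. Also, $l$ is a power of $\pi$ up to a unit. So $\pi$ is a normal non-zero divisor in the radical, with quotient $\F[[\Gamma]]$ and $\bigcap_i\pi^i\OO=0$. Hence $\OO$ is a domain, and its global dimension is finite by \cite[7.3.7]{MR}.

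Let $\sum r_gg$ be central, where $g$ runs through representatives of $P/Z$. If $g\notin Z$, some $x$ conjugates $g$ to $gz$. Then $r_g=zr_g$, so $r_g=0$. Thus $R$ is the centre of $\OO$. The ring $\OO[1/l]$ is a twisted group algebra of a finite group over the $\Q$-algebra $R[1/l]$, so it is separable. This proves (ii).

The minimal polynomial of $g$ over $\Qu(R)$ is $X^{c(g)}-g^{c(g)}$, which has odd degree. This gives (iii).

The $\pi$-adic valuation extends to $D(P)$, with residue field $\Qu(\F[[\Gamma]])$. By (\ref{pi}), inner automorphisms act trivially on this field. By Wedderburn's factorization theorem, $\nr(u)$ is a product of $n$ conjugates of $u$, and (iv) follows.\hfill$\Box$

\begin{proposition}\label{wedd}
Let $G$ be pro-$l$ and let $A$ be a simple component of $\QQ G$. There are an open subgroup $U$ of $G$ and a basic quotient $P$ of $U$ by a finite normal subgroup such that $A$ is a full matrix ring over $D(P)$. The resulting map $K_1(\QQ G)\to K_1(A)\cong K_1(D(P))$ is the restriction to $K_1(\QQ U)$, followed by the map induced by $\QQ U\to\QQ P\to D(P)$.
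\end{proposition}
\textbf{Proof:}
We use induction on $|H|$. After dividing by the kernel of $H\to A^\times$, we may assume that this map is injective. If $H=1$, there is nothing to prove. If $H\neq 1$ is cyclic, then $\nu$ vanishes in the field $Z(A)$, and $A=D(G)$.

Otherwise $H$ contains a subgroup $V\cong(\Z/l)^2$ that is normal in $G$, by \cite[III.7.5]{Hu} applied to $G/\Gamma_0$. As $Z(A)$ is a field, $V$ is not central, so its centralizer $G_1$ has index $l$. One subgroup $V_0$ of order $l$ in $V$ is central in $G$. The others, $V_1,\dots,V_l$, are permuted transitively with stabilizer $G_1$.

Let $\varepsilon_i=\frac1l\sum_{v\in V_i}v\in A$. Then $\varepsilon_0=0$, and so $\varepsilon_1,\dots,\varepsilon_l$ are conjugate orthogonal idempotents with sum $1$. Hence $A$ is the ring of $l\times l$ matrices over $A_1=\varepsilon_1A\varepsilon_1$. Since $\varepsilon_1g\varepsilon_1=0$ for $g\notin G_1$, the algebra $A_1$ is a simple component of $\QQ(G_1/V_1)$.

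The surjection $A_1\otimes_{\QQ G_1}\QQ G\to\varepsilon_1A$ is bijective, because both sides are free of rank $l$ over $A_1$. Therefore $K_1(\QQ G)\to K_1(A)\cong K_1(A_1)$ is restriction to $G_1$ followed by projection. Now apply the induction hypothesis to $G_1/V_1$ and $A_1$.\hfill$\Box$

\section{Adapting Quillen's argument}

In this section and the next, $P$ is a non-abelian basic group and $D=D(P)$. We set $B=\OO[1/l]$. Let $\T^i$ be the category of finitely generated left $B$-modules whose support in $\mathrm{Spec}\,R[1/l]$ has codimension at least $i$.

\begin{lemma}\label{quillen}
For $i=1,2$, the inclusion $\T^i\to\T^{i-1}$ induces the zero map on all $K$-groups.
\end{lemma}
\textbf{Proof:}
The ideal $R\cap\pi\OO$ is generated by $\zeta-1$, which is a unit in $B$. So every module in $\T^1$ is killed by some $f\in R\setminus\pi\OO$. As $K$-theory commutes with filtered unions, it suffices to fix $f$ and to consider the modules $M\in\T^i$ killed by $f$.

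There is a surjection $\Gamma\to\Z_l$ such that $f$ has non-zero image in $\F[[\Z_l]]$. Indeed, for $d\geq 2$ the elements $\gamma-1$ with $\gamma\in S$ generate infinitely many distinct prime ideals of height one in $\F[[\Gamma]]$. One of them does not contain $f$, so we can pass to $\Gamma/\gamma^{\Z_l}$ and repeat.

Let $P_1$ be the kernel of $P\to\Z_l$ and let $g\in P$ lift a generator. Let $\OO_1$ be the image of $\Lambda P_1$ in $\OO$, and put $B_1=\OO_1[1/l]$. Then $\OO=\prod_{j\geq0}(g-1)^j\OO_1$ is flat over the noetherian ring $\OO_1$.

Write $M=M_0[1/l]$ with a finitely generated $\OO$-submodule $M_0$. The quotient $M_0/\mathrm{rad}(\OO_1)M_0$ is finitely generated over the finite ring $\F[[\Z_l]]/(f)$. By the topological Nakayama lemma, $M_0$ is finitely generated over $\OO_1$. We claim that the functorial sequence of $B$-modules
\begin{equation}\label{char}
0\to B\otimes_{B_1}M\xrightarrow{\,1-\vartheta\,}B\otimes_{B_1}M\to M\to 0,\qquad \vartheta(x\otimes y)=xg^{-1}\otimes gy,
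\end{equation}
is exact. We have $\OO\otimes_{\OO_1}M_0=\Z_l[[g^{\Z_l}]]\,\widehat\otimes_{\Z_l}M_0$. The automorphism $g^j\otimes y\mapsto g^j\otimes g^jy$ of this group turns $\vartheta$ into $g^{-1}\otimes 1$ and the multiplication map into the augmentation. The claim follows.

For $i=1$, we conclude by applying Quillen's additivity theorem to (\ref{char}). For $i=2$, we have to check in addition that $B\otimes_{B_1}M$ lies in $\T^1$. The image $R_1$ of $\Lambda(Z\cap P_1)$ in $R$ is a power series ring over $\oo[\zeta]$ in $d-1$ variables, and $M$ is finitely generated over $R_1[1/l]$. If $R_1$ acted faithfully on $M$, then $R[1/l]/\mathrm{Ann}(M)$ would be a finite extension of $R_1[1/l]$ and would have dimension $d-1$. This is impossible for $M\in\T^2$. So a non-zero element of $R_1$ kills $M$, and it also kills $B\otimes_{B_1}M$.\hfill$\Box$

\begin{proposition}\label{units}
The image of $K_1(\OO)\to K_1(D)$ contains $SK_1(D)$. The kernel consists of the classes of the elements $\pi v\pi^{-1}v^{-1}$ with $v\in\OO^\times$.
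\end{proposition}
\textbf{Proof:}
By Lemma \ref{order}(i), the $K$-theory of $\OO$ and $B$ is that of their finitely generated modules. Localization and Lemma \ref{quillen} give an exact sequence
$$0\to K_1(B)\to K_1(D)\to K_0(\T^1/\T^2)=\bigoplus_\p\Z,$$
where $\p$ runs through the primes of height one of $R[1/l]$. Here we have used that the Azumaya algebra $B_\p$ has only one simple module. For $0\neq x\in B$, the $R_\p$-length of $B_\p/B_\p x$ is $n\,v_\p(\nr\, x)$. Hence $SK_1(D)\subseteq K_1(B)$.

Localization and d\'evissage also give an exact sequence
$$\F[[\Gamma]]^\times\to K_1(\OO)\to K_1(B)\to\Z,$$
in which $\pi\in B^\times$ maps to a generator of $\Z$. As $\nr(\pi)\notin R^\times$, an element of $K_1(B)$ of reduced norm $1$ comes from $K_1(\OO)$.

Finally, let $v\in\OO^\times$. In the resolution $0\to\OO\xrightarrow{\cdot\pi}\OO\to\F[[\Gamma]]\to0$, right multiplication by $v$ on the middle term induces right multiplication by $\pi v\pi^{-1}$ on the left term. This identifies the image of $\F[[\Gamma]]^\times$.\hfill$\Box$

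\section{The reduced Whitehead group}

\subsection{The integral logarithm}

Let $Q$ be a finite $l$-group and $T(Q)$ the free $\oo$-module on its conjugacy classes. The logarithm $\log:K_1(\oo[Q])\to T(Q)[1/l]$ is characterized by $\chi(\log u)=\log\det_\chi(u)$ for all characters $\chi$. Define
$$\Phi\Big(\sum a_g[g]\Big)=\sum\varphi(a_g)[g^l],\qquad \omega\Big(\sum a_g[g]\Big)=\prod g^{\Tr_{\oo/\Z_l}(a_g)}\in Q^\ab,\qquad \LL=\Big(1-\frac{\Phi}{l}\Big)\log.$$
The operator $1-\Phi/l$ is injective on $T(Q)[1/l]$, because the eigenvalues of $\Phi$ are zero or roots of unity. By \cite[Theorems 6.6 and 7.3]{Ol}, the sequence
$$1\to\F^\times\times Q^\ab\times SK_1(\oo[Q])\to K_1(\oo[Q])\xrightarrow{\LL}T(Q)\xrightarrow{\omega}Q^\ab\to1$$
is exact. By \cite[Theorem 8.6]{Ol}, we have $SK_1(\oo[Q])\cong H_2(Q)/H_2^\ab(Q)$, where $H_2^\ab(Q)$ is the subgroup of $H_2(Q,\Z)$ generated by the classes coming from abelian subgroups.

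\begin{lemma}\label{sk}
If $[Q,Q]$ is cyclic, then $SK_1(\oo[Q])=1$.
\end{lemma}
\textbf{Proof:}
Otherwise there is a surjection $H_2(Q)\to\Z/l$ that kills $H_2^\ab(Q)$. By the universal coefficient theorem, it belongs to a central extension $\tilde Q$ of $Q$ by $\Z/l$. The kernel $\Z/l$ lies in $[\tilde Q,\tilde Q]$. It contains no commutator except $1$, because commuting elements of $Q$ have commuting lifts. But $[\tilde Q,\tilde Q]$ is abelian with at most two generators, and in a finite $l$-group such a derived subgroup consists of commutators (\cite[Theorem A]{Gu}, see also \cite{FH}). This is a contradiction.\hfill$\Box$

The group $K_1(\Lambda P)$ is the projective limit of the compact groups $K_1(\oo[Q])$ over the finite quotients $Q$ of $P$ (see \cite[1.5.1]{FK} and \cite{SV2}). With $T=\varprojlim T(Q)$, we thus obtain an exact sequence
\begin{equation}\label{log}
1\to\F^\times\times P^\ab\to K_1(\Lambda P)\xrightarrow{\LL}T\xrightarrow{\omega}P^\ab\to1.
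\end{equation}
The same holds for $\Gamma$ in place of $P$. The maps $\log$ and $\LL$ have the same kernel.

A distribution is a finitely additive function on the compact open subsets of a profinite set, and a measure is an $\oo$-valued distribution. By spreading the coefficient of each conjugacy class evenly over its elements, we identify $\varprojlim T(Q)[1/l]$ with the conjugation invariant $\oo[1/l]$-valued distributions on $P$.

A \emph{cell} is a coset $Y=gW$ of an open subgroup $W$ of the torsion-free group $Z^{l^m}$. It maps bijectively onto its image $\bar Y\subseteq\Gamma$, the function $c$ has a constant value $c(Y)$ on it, and $Y^l=g^lW^l$ is again a cell. A cell either consists of $l$-th powers or contains none, and all sufficiently small cells of the first kind have the form $Y^l$.

Let $t$ be a conjugation invariant distribution. By Lemma \ref{group}(i), $t$ is invariant under translation by $z$ outside $Z$, and $\nu$ acts there as $l$. The same lemma gives
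\begin{align}
t\in T\ &\Longleftrightarrow\ c(Y)\,t(Y)\in\oo\mbox{ for all cells }Y,\label{inT}\\
t\in \nu T\ &\Longleftrightarrow\ t \mbox{ is $z$-invariant and } c(Y^l)\,t(Y)\in\oo\mbox{ for all cells }Y.\label{innuT}
\end{align}

Let $\X$ be the group of conjugation invariant and $z$-invariant distributions $t$ with $(1-\Phi/l)t\in T$. For $u\in K_1(\Lambda P)$, we write $\nr(u)$ for the reduced norm of its image in $K_1(D)$. We set
\begin{align*}
\V&=\{u\in K_1(\Lambda P):\ \nr(u)=1\},\\
\tilde\V&=\{u\in K_1(\Lambda P):\ u\mapsto 1\in\F[[\Gamma]]^\times,\ \log u\in\X\}.
\end{align*}

\begin{lemma}\label{V}
We have $\V\subseteq\tilde\V$ and $\nr(\tilde\V)\subseteq C\cap Z$.
\end{lemma}
\textbf{Proof:}
Since $\Lambda P$ is local, every class in $K_1(\Lambda P)$ is represented by a unit $u$. Let $J$ be the kernel of $\Lambda P\to\F[[\Gamma]]$. If $\nr(u)=1$, then $u\in1+J$ by Lemma \ref{order}(iv), because $n$ is a power of $l$.

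Now let $u\in 1+J$ be arbitrary. As $J^{l^m}\subseteq l\Lambda P$, the series $\log u$ converges $l$-adically in $\Lambda P[1/l]$. By Lemma \ref{order}(iii), $\log\nr(u)=\tr(\log u)$ is $n$ times the image of $(\log u)|_Z$ in $R[1/l]$. It vanishes if and only if $\log u$ is $z$-invariant, that is, if and only if $\log u\in\X$. On the other hand, $\nr(u)$ lies in $1+(\zeta-1)R$, where the kernel of $\log$ is $\langle\zeta\rangle=C\cap Z$.\hfill$\Box$

Next, we determine $\X$. Let $\M$ be the group of distributions $f$ on $\Gamma$ with values in $l^{-s}\oo/\oo$ such that
\begin{equation}\label{scale}
f(X^l)=\varphi f(X)\quad\mbox{for all compact open } X\subseteq\Gamma
\end{equation}
and $b\rho\cdot f|_S=0$. For $t\in\X$, we define
$$f_t(X)=\varphi^{-k}\,t\big(\{g^{l^k}:\bar g\in X\}\big)\ \bmod\oo\qquad(k\geq m).$$

\begin{lemma}\label{X}
The value $f_t(X)$ does not depend on $k$, and $t\mapsto f_t$ induces an isomorphism $\X/\nu T\cong\M$. If $\tilde f\in l^{-s}\oo[[\Gamma]]$ lifts $f\in\M$, then the $C$-invariant distribution given on cells by $t(Y)=\tilde f(\bar Y)$ is a preimage of $f$.
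\end{lemma}
\textbf{Proof:}
By Lemma \ref{group}(ii), the preimage of $Y^l$ under the $l$-th power map is the disjoint union of the $l$ cells $Yz^i$. For $z$-invariant $t$, we thus have $(\Phi t/l)(Y^l)=\varphi t(Y)$. By (\ref{inT}), the condition $(1-\Phi/l)t\in T$ now splits into two:
\begin{align}
c(Y^l)\big(t(Y^l)-\varphi t(Y)\big)&\in\oo\quad\mbox{for all cells }Y,\label{A}\\
c(Y)\,t(Y)&\in\oo\quad\mbox{for all cells $Y$ without $l$-th powers.}\label{B}
\end{align}

Assume (\ref{A}). For $k\geq m$, the map $\bar g\mapsto g^{l^k}$ is an open embedding of $\Gamma$ into $Z$, and $c=1$ on $Z$. Hence $f_t$ is a distribution with values in $\oo[1/l]/\oo$, it is independent of $k$, and it satisfies (\ref{scale}). Applying (\ref{A}) to $Y,Y^l,Y^{l^2},\dots$ gives
\begin{equation}\label{tf}
c(Y^l)\,t(Y)\equiv c(Y^l)\,f_t(\bar Y)\ \bmod\oo.
\end{equation}
By (\ref{innuT}) and (\ref{tf}), we have $f_t=0$ if and only if $t\in\nu T$.

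Again by (\ref{tf}), condition (\ref{B}) says that $c(g)f_t$ vanishes on a neighbourhood of $\bar g$ whenever $g$ is not an $l$-th power. For $\bar g=1$, this means that $l^sf_t$ vanishes near $1$, or equivalently everywhere, by (\ref{scale}). Every other $\bar g$ has the form $\gamma^{l^k}$ with $\gamma\in S$. By (\ref{scale}), an integer multiple of $f_t$ vanishes near $\gamma^{l^k}$ if and only if it vanishes near $\gamma$. By Lemma \ref{rho}, these remaining conditions amount to $b\rho\cdot f_t|_S=0$. Thus, given (\ref{A}), condition (\ref{B}) is equivalent to $f_t\in\M$.

Finally, the distribution $t(Y)=\tilde f(\bar Y)$ satisfies (\ref{A}) and $f_t=f$, both by (\ref{scale}).\hfill$\Box$

For $u\in\tilde\V$, we abbreviate $f_u=f_{\log u}$.

\subsection{Commutators with $\pi$}

We choose a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma$ such that $\gamma_1$ acts on $C$ as $\exp(l^{m-s})$ and $\gamma_2,\dots,\gamma_d$ act trivially. Let $\lambda:\Gamma\to\Z_l$ be the first coordinate and put $\kappa=\exp(l^{m-s}\lambda)$. Then $g^{-1}hg=h^{\kappa(\bar g)}$, and $b(\gamma)$ is the order of $\lambda(\gamma)$ in $\Z/l^s$.

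Conjugation by $\pi$ lifts to $\Lambda P$ as follows. The ring $\Lambda P[1/l]$ is the product of $\Lambda\Gamma[1/l]$ and a factor in which $h-1$ is invertible. Let $\sigma$ be the twist $\gamma\mapsto\kappa(\gamma)\gamma$ on the first factor and $x\mapsto(h-1)x(h-1)^{-1}$ on the second. Checking on both factors, we find
$$\sigma(g)=g\sum_{i\geq0}\binom{\kappa(\bar g)}{i+1}(h-1)^i,$$
so $\sigma$ maps $\Lambda P$ into itself.

Let $\N\subseteq\V$ be the subgroup generated by the classes of $1+\nu\Lambda P$ and of the $\sigma(v)v^{-1}$ with $v\in(\Lambda P)^\times$. The map $K_1(\Lambda P)\to K_1(\OO)$ is onto, and its kernel is the image of $1+\nu\Lambda P$. Proposition \ref{units} therefore gives
\begin{equation}\label{VN}
SK_1(D)\cong\V/\N.
\end{equation}
Because $\nu^2=l\nu$ and $l$ is odd, $\log$ and $\exp$ are mutually inverse bijections between $1+\nu\Lambda P$ and $\nu\Lambda P$. Hence
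\begin{equation}\label{nu}
\log(1+\nu\Lambda P)=\nu T.
\end{equation}

\begin{lemma}\label{comm}
The distributions $f_u$ with $u=\sigma(v)v^{-1}$, $v\in(\Lambda P)^\times$, form the subgroup
$$\M_0=\{f\in\M:\ b\cdot f|_S=0\}.$$
\end{lemma}
\textbf{Proof:}
If $\chi$ is an irreducible character with open kernel that is non-trivial on $C$, then $\det_\chi(u)=1$. So $\log u$ is $C$-invariant, and
$$(\log u)(Y)=l^{-m}\log(\sigma(\bar v)/\bar v)(\bar Y),$$
where $\bar v$ is the image of $v$ in $\Lambda\Gamma$.

Multiplication of measures by the function $\lambda$ is a derivation $\delta$ of $\Lambda\Gamma$, and $\sigma=\exp(l^{m-s}\delta)$ on $\Lambda\Gamma$. Put $w=\delta(\bar v)/\bar v$. Differentiation with respect to $x$ proves the formal identity
$$\log\big(\exp(x\delta)(\bar v)/\bar v\big)=\sum_{j\geq1}\frac{x^j}{j!}\,\delta^{j-1}w.$$
We may substitute $x=l^{m-s}$, since $m>s$ and $l$ is odd. This yields $\log(\sigma(\bar v)/\bar v)=l^{m-s}\eta w$ for a continuous function $\eta:\Gamma\to\Z_l$ with $\eta(1)=1$. Consequently,
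\begin{equation}\label{fw}
f_u(X)=l^{-s}\varphi^{-k}w(X^{l^k})\ \bmod\oo\qquad\mbox{for large }k.
\end{equation}

Let $y=\LL(\bar v)=\frac1l\log(\bar v^l/\Phi(\bar v))$. From $\delta\Phi=l\Phi\delta$ we get $\lambda y=w-\Phi w$. The measure $\Phi w$ vanishes on $S$ and satisfies $(\Phi w)(X^l)=\varphi w(X)$. For $X\subseteq S$, formula (\ref{fw}) thus becomes
\begin{equation}\label{fy}
f_u(X)=l^{-s}\sum_{j=0}^k\varphi^{-j}(\lambda y)(X^{l^j})\ \bmod\oo.
\end{equation}
If $b$ has the constant value $b_0$ on $X$, then $b_0\lambda\equiv0\bmod l^s$ on all $X^{l^j}$. Hence $f_u\in\M_0$.

Conversely, let $f\in\M_0$. On the part of $S$ where $b=l^i>1$, the function $\lambda$ is $l^{s-i}$ times a unit. So $f|_S=l^{-s}\lambda y\bmod\oo$ for some measure $y$ supported in $S$. By (\ref{scale}), we have $f(S)=(1-\varphi)f(\Gamma)$, which has trace zero. Therefore
$$\lambda(\omega(y))=\Tr_{\oo/\Z_l}\big((\lambda y)(S)\big)\equiv0\bmod l^s.$$
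As $\Tr_{\oo/\Z_l}$ is onto, we can achieve $\omega(y)=1$ by adding to $y$ an $\oo$-linear combination of the point measures $l^s[\gamma_1],[\gamma_2],\dots,[\gamma_d]$. This does not change $l^{-s}\lambda y\bmod\oo$. By (\ref{log}) for $\Gamma$, we then have $y=\LL(\bar v)$ for some $v\in(\Lambda P)^\times$, and (\ref{fy}) shows that $f_u=f$ on $S$.

By (\ref{scale}), the difference $f-f_u$ is concentrated at $1\in\Gamma$, and its mass is fixed by $\varphi$. It is thus an integer multiple of $l^{-s}[1]$. By (\ref{fw}), the distribution $l^{-s}[1]$ is obtained from $\bar v=\gamma_1$, for which $w=1$. Since $v\mapsto f_u$ is a homomorphism, the lemma follows.\hfill$\Box$

\begin{lemma}\label{quot}
For $f\in\M$, let $\tilde f\in l^{-s}\oo[[\Gamma]]$ be a lift. Then $f\mapsto b\rho\cdot\tilde f|_S$ induces an isomorphism
$$\M/\M_0\cong\oo[[S]]/\rho\,\oo[[S]].$$
\end{lemma}
\textbf{Proof:}
The map is well defined and has kernel $\M_0$. For surjectivity, let $y\in\oo[[S]]$. By Lemma \ref{rho}, $y/(b\rho)$ has values in $l^{-s}\oo$. We have $b(\gamma_1)=l^s$ and hence $\rho(\gamma_1)=1$. Adding an $\oo$-multiple of $[\gamma_1]$ does not change the class of $y$, so we may assume that $f_0=y/(b\rho)\bmod\oo$ has total mass zero.

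Then $\Phi^jf_0$ is supported in $\Gamma^{l^j}$ and has total mass zero. It therefore vanishes on any given compact open set for large $j$. Thus $f=\sum_{j\geq0}\Phi^jf_0$ is a distribution. It satisfies (\ref{scale}) and restricts to $f_0$ on $S$, so it is a preimage of $y$.\hfill$\Box$

\subsection{The formula}

We can now compute $SK_1(D)$.

\begin{theorem}\label{main}
Let $G$ be a pro-$l$ extension of $\Z_l^d$ by a finite group. Let $A$ be a simple component of $\QQ G$, let $n$ be its Schur index, and let $P$ be a basic group attached to $A$ by Proposition \ref{wedd}. Then
$$SK_1(A)\ \cong\ SK_1(D(P))\ \cong\ C_n/[P,P]\ \times\ \oo[[S]]/\rho\,\oo[[S]].$$
\end{theorem}
\textbf{Proof:}
If $P$ is abelian, all terms are trivial, so we assume that it is not. Note that $[P,P]=C_e\subseteq C_n$ by Lemma \ref{order}(iii). We construct two homomorphisms on $\tilde\V$ and show that together they identify $\V/\N$ with the right-hand side. The theorem then follows from (\ref{VN}).

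\emph{The homomorphism $\theta$.} Let $\theta:\tilde\V\to\oo[[S]]/\rho\,\oo[[S]]$ be the composite of $u\mapsto f_u$ with the map of Lemma \ref{quot}. It is trivial on $C$, and it is trivial on $\N$ by (\ref{nu}) and Lemma \ref{comm}.

Conversely, let $u\in\V$ with $\theta(u)=0$. By Lemmas \ref{X} and \ref{comm} and by (\ref{nu}), we can change $u$ by an element of $\N$ so that $\log u=0$. Then $u\in\F^\times\times P^\ab$ by (\ref{log}). As $u$ maps to $1$ in $\F[[\Gamma]]$, it is the class of some $\xi\in C$, and $\xi^n=\nr(\xi)=1$. Hence
\begin{equation}\label{ker}
\ker(\theta|_\V)=\N\cdot C_n.
\end{equation}

\emph{The homomorphism $r$.} Put $\bar C=C/[P,P]$ and fix a splitting $P^\ab=\bar C\times\Gamma$. We define $r:\tilde\V\to\bar C$, where we may assume $\bar C\neq1$. Let $\chi$ be a faithful character of $\bar C$, viewed as a linear character of $P$. It kills all $C$-invariant distributions, and $\chi(\nu)=l$ because $z\in[P,P]$. Lemma \ref{X} therefore gives $\chi(\X)\subseteq l\oo[\chi]$.

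For $u\in\tilde\V$, the principal unit $\chi(u)$ thus differs from $\exp(\chi(\log u))\in1+l\oo[\chi]$ by an $l$-power root of unity in $\oo[\chi]$. These roots of unity form the group $\chi(\bar C)$, so we can define $r(u)\in\bar C$ by
$$\chi(u)=\chi(r(u))\cdot\exp(\chi(\log u)).$$
The homomorphism $r$ is trivial on $\N$, and on $C$ it is the natural projection.

\emph{Surjectivity.} We claim that every $x\in\oo[[S]]/\rho\,\oo[[S]]$ equals $\theta(u)$ for some $u\in\V$ with $r(u)=1$. Let $\oo'/\oo$ be unramified of degree $l^m$, and mark the objects formed over $\oo'$ by a prime. Since $\Tr=\Tr_{\oo'/\oo}$ is onto, we have $x=\Tr(x')$ for some $x'\in\oo'[[S]]/\rho\,\oo'[[S]]$. By Lemmas \ref{X} and \ref{quot}, $x'$ comes from some $t\in\X'$ of the form $t(Y)=\tilde f(\bar Y)$, with $\tilde f\in l^{-s}\oo'[[\Gamma]]$.

We check that $\omega((1-\Phi/l)t)=1$ in $\bar C\times\Gamma$. The image of $t$ on $P^\ab$ is $t^\ab=e\tilde f\cdot\sum_{\xi\in\bar C}\xi$. This is a measure, because $l^s\mid e$. From $\omega(\Phi t^\ab)=\omega(t^\ab)^l$ we see that $\omega((1-\Phi/l)t)$ is killed by $l$, so its $\Gamma$-component is trivial. If $\bar C\neq1$, the image of $(1-\Phi/l)t$ in $\oo'[\bar C]$ has the form
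$$a\sum_{\xi\in\bar C}\xi-\varphi(a)\sum_{\xi\in\bar C^l}\xi,\qquad a\in\oo'.$$
It is killed by $\omega$, since the elements of an abelian group of odd order have product $1$.

By (\ref{log}), there is now a $u'\in K_1(\oo'[[P]])$ with $\log u'=t$. Its image in $\oo'[[\Gamma]]^\times$ has logarithm $l^m\tilde f\in l\oo'[[\Gamma]]$, so it differs from $\exp(l^m\tilde f)$ by an element of $\F'^\times\times\Gamma$. After multiplying $u'$ by an element of $\F'^\times\times P^\ab$, we may therefore assume $u'\in\tilde\V'$. Lemma \ref{V} then gives $\nr(u')\in C\cap Z$.

Let $u\in K_1(\Lambda P)$ be the norm of $u'$. Then $\log u=\Tr(t)$. The elements $\nr(u)$ and $\chi(u)$ are the products of the $l^m$ conjugates of $\nr(u')$ and $\chi(u')$ under the Galois group of $\oo'/\oo$, which fixes the roots of unity of $l$-power order. Hence
$$\nr(u)=\nr(u')^{l^m}=1,\qquad r(u)=r(u')^{l^m}=1,\qquad\theta(u)=\Tr(x')=x,$$
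as claimed.

The claim and (\ref{ker}) show that $r(\V)=C_n/[P,P]$, and that
$$(r,\theta):\ \V/\N\longrightarrow C_n/[P,P]\times\oo[[S]]/\rho\,\oo[[S]]$$
is bijective.\hfill$\Box$

\begin{corollary}\label{cases}
\begin{enumerate}
\item If $C$ is central in $P$, then $SK_1(D(P))$ is cyclic of order $\min(n,|C|)/e$.
\item If $C$ is not central, then $SK_1(D(P))$ is trivial or uncountable. It is trivial if and only if all $A_\gamma$ are cyclic.
\item If $G$ is pro-$l$ and $d\leq2$, then $SK_1(\QQ G)=1$.
\end{enumerate}
\end{corollary}
\textbf{Proof:}
In (i) we have $s=0$, so $\rho=1$ by Lemma \ref{rho}.

For the other parts, let $P_0$ be the preimage of $\ker\lambda$ in $P$. If $P_0Z/Z$ is cyclic, then $P/Z$ is metacyclic and $n^2\leq e^2$. In that case $n=e$ and $C_n=[P,P]$.

In (ii), the second factor in Theorem \ref{main} is uncountable unless all $A_\gamma$ are cyclic. Suppose that they are. For $d=1$ we have $P_0=C$. For $d\geq2$, the group $P_0$ is the union of the abelian groups $P_\gamma$ with $\lambda(\gamma)=0$. So $P_0Z/Z$ is a union of cyclic groups, all of which contain $CZ/Z\neq1$. It has only one subgroup of order $l$ and is therefore cyclic, as $l$ is odd.

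In (iii), for $d=1$ we have $A_\gamma=1$ and $P_0=C$. For $d=2$, the group $P$ is generated by $P_\gamma$ and one further element $x$. The map $g\mapsto[g,x]$ is a homomorphism $Z(P_\gamma)\to C$ with kernel $Z\cap P_\gamma$. Thus all $A_\gamma$ are cyclic, including $A_{\gamma_2}=P_0Z/Z$.\hfill$\Box$

We close this section with two examples, which show that the bound $d\leq 2$ is sharp. Let $l=3$, $\oo=\Z_3$ and $C=\langle h\rangle\cong\Z/9$.

First, let $P=(C\times y^{\Z_3})\rtimes(g^{\Z_3}\times x^{\Z_3})$ with
$$h^g=h^4,\qquad y^g=y,\qquad h^x=h,\qquad y^x=yh^3.$$
This is a central product of the group in the example of \cite{La1} with a group of Heisenberg type. We have $d=3$, $[P,P]=\langle h^3\rangle$ and $P/Z\cong(\Z/3)^4$. Hence $\QQ P=\QQ P^\ab\times D(P)$ and $n=9$. Let $\gamma=\bar g^i\bar x^j\bar y^k\in S$. If $3\nmid i$, then $A_\gamma=1$. If $3\mid i$, then $P_\gamma$ is abelian and $A_\gamma\cong(\Z/3)^2$. With $S_0=\{\gamma\in S:3\mid i\}$, we obtain
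$$SK_1(\QQ P)\cong\Z/3\times\F_3[[S_0]].$$
This is a product of countably infinitely many copies of $\Z/3$.

Second, let $P_2=(C\times x^{\Z_3})\rtimes g^{\Z_3}$ with $h^g=h^4$ and $x^g=xh$. Then $SK_1(\QQ P_2)=1$, since $d=2$. In $P=P_2\times y^{\Z_3}$, the elements $h$ and $g^3y$ commute and generate a subgroup $(\Z/3)^2$ of $P/Z$. The image of $g^3y$ lies in $S$, so $SK_1(\QQ P)$ is uncountable. Thus a single central variable can make a trivial reduced Whitehead group uncountable.

\begin{remark}
\upshape The formula is proved for pro-$l$ groups only. Its proof relies on the group ring structure, and it does not settle Suslin's conjecture for arbitrary fields of cohomological dimension $3$.
\end{remark}

\section{Uniqueness}

We now allow $H$ to be any finite group.

\begin{theorem}\label{unique}
Let $G$ be an extension of $\Z_l^d$ by a finite group. Then
$$(\nr,\partial):\ K_1(\QQ G)\longrightarrow Z(\QQ G)^\times\times K_0T(\Lambda G)$$
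is injective. Equivalently, $\partial$ embeds $SK_1(\QQ G)$ into $K_0T(\Lambda G)$.
\end{theorem}
\textbf{Proof:}
An element of the kernel is the image of some $u\in K_1(\Lambda G)$ with trivial reduced norm. The ring $\Lambda G[1/l]$ is separable over $\Lambda\Gamma_0[1/l]$, hence Azumaya over its centre. Every absolutely irreducible representation of $G$ with open kernel is obtained from it by base change along a character of the centre. As reduced norms commute with base change, all $\det_\chi(u)$ are trivial. Thus $u$ lies in
$$SK_1(\Lambda G):=\varprojlim_W SK_1(\oo[G/W]),$$
where $W$ runs through the open subgroups of $\Gamma_0$. We have to show that this group maps trivially to $K_1(\QQ G)$.

First, let $G$ be pro-$l$. Restriction to open subgroups and passage to quotients preserve $SK_1$. By Proposition \ref{wedd}, the image of $u$ in $K_1(A)$, for a simple component $A$, therefore comes from $SK_1(\Lambda P)$ for a basic group $P$. This group is trivial by Lemma \ref{sk}.

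In general, $SK_1(\oo[G/W])$ is finite and is generated by induction from $l$-elementary subgroups \cite[Theorems 12.4 and 12.5]{Ol}. Let $E_1,\dots,E_k$ be the preimages in $G$ of the $l$-elementary subgroups of $G/\Gamma_0$. Every $l$-elementary subgroup of $G/W$ lies in some $E_i/W$. Passing to the limit, we see that
$$\bigoplus_iSK_1(\Lambda E_i)\to SK_1(\Lambda G)$$
is onto. Each $E_i$ is the product of a cyclic group of order prime to $l$ and a pro-$l$ group $U_i$. So $\Lambda E_i$ is a product of rings $\oo'[[U_i]]$ with $\oo'$ unramified. By the first case, $SK_1(\Lambda E_i)$ maps trivially to $K_1(\QQ E_i)$, and hence to $K_1(\QQ G)$.\hfill$\Box$

\begin{corollary}
Let $G$ be a one-dimensional Galois group as in the main conjecture of Ritter and Weiss. Then $SK_1(\QQ G)=1$. In particular, at most one $\Theta\in K_1(\QQ G)$ satisfies $\Det(\Theta)=L$, where $L$ is the Iwasawa $L$-function.
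\end{corollary}
\textbf{Proof:}
By the main result of \cite{La2}, it suffices to prove the vanishing for one-dimensional pro-$l$ groups and all finite unramified coefficient rings $\oo$. This is contained in Corollary \ref{cases}(iii). The kernel of the map $\Det$ of \cite{RW1} is $SK_1(\QQ G)$.\hfill$\Box$

\end{document}
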